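# The local scaling limits of discrete interlaced particle systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study uniformly random Gelfand–Tsetlin patterns with an arbitrary deterministic top row, and classify their diffusive local limits away from the three lattice directions. The limits are the extended sine process and a family of determinantal processes indexed by real entire functions of order at most four with real zeros. Every site at which the pattern is dilute has an explicit scale at which the pattern is asymptotically a member of this family. Other scales give no further non-degenerate limits. Moreover, every member occurs at every singular boundary point of the liquid region. This proves, in a strong form, the non-universality conjecture of Duse and Metcalfe. The analysis uses contours whose shape does not depend on the top row.

## 1. Introduction

### 1.1 Overview of the model and the results

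A discrete Gelfand–Tsetlin pattern of depth $n$ is an array of integers $y^{(r)}_i$, $1\le i\le r\le n$, with
$$y_i^{(r+1)}\ge y_i^{(r)}>y_{i+1}^{(r+1)}.$$
The sites $(y_i^{(r)},r)$ are *particles*, and all other sites are *holes*. We fix the top row $x_1>\dots>x_n$ and choose the rest of the pattern uniformly. Equivalently, we choose a uniform lozenge tiling of a trapezoid with arbitrary dents along one side.

If the top rows have a limiting density, the rescaled pattern has a liquid region $\mathcal L$ [DM15]. Inside $\mathcal L$ the local limit is the discrete sine process [Pet14, Gor17]. At typical points of the edge of $\mathcal L$, Duse and Metcalfe [DM18] obtained the extended Airy kernel under regularity conditions on the top row. They also found that $\partial\mathcal L$ can have singular parts, and conjectured that the local behaviour there is not universal ([DM18, §1.5], [DM20]). This raises two questions: what happens at those points, and what is the full list of local limits? Theorems 1.2–1.4 give the following answer.

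**Theorem 1.1 (informal).** *Away from the lattice directions, every non-degenerate local limit at a non-liquid point is either the sine process or the determinantal process attached to an entire function*
$$\Phi(\zeta)=\zeta^k e^{-\alpha_4\zeta^4+\alpha_3\zeta^3+\alpha_2\zeta^2+\alpha_1\zeta}\prod_j\Big(1-\frac{\zeta}{a_j}\Big)\exp\Big(\frac{\zeta}{a_j}+\frac{\zeta^2}{2a_j^2}+\frac{\zeta^3}{3a_j^3}\Big),\tag{1.1}$$
*where the parameters are real, $k\in\mathbb Z_{\ge0}$, $\alpha_4\ge0$ and $\sum_j a_j^{-4}<\infty$. The process determines $\Phi$, unless it is empty. All of these processes occur at each singular point, for suitable top rows with the given limiting density.*

Several members of the family are familiar. The functions $e^{\zeta^3/3}$ and $e^{-\zeta^4/4}$ give the extended Airy and Pearcey kernels [TW06], and polynomials give Hermitian Brownian motion with drift. Adding zeros to the first two gives Airy kernels with wanderers [BP08, AFM10, Dim24] and Pearcey kernels with inliers [ADMV11]. Those papers construct particular limits. Here we show that the list is complete.

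The universality theorems for polygons and general domains [Agg23, AH25, HYZ24, Hua26] concern the bulk, regular edge points and cusps, but not singular boundaries. The closest work on singular behaviour is [CKLW18, CNV20], which treats Dyson Brownian motion under specific assumptions on the initial density. Entire functions were used to describe infinite Dyson Brownian motions in [KT10]. Aggarwal and Huang [AH26] ask for a classification of Brownian Gibbsian line ensembles with a top curve. We consider only limits of Gelfand–Tsetlin patterns, but these need not have a top or a bottom curve.

Our starting point is the root counting of [DM15, Gor17]. We write it as a factorisation of a logarithmic derivative into a quadratic and a Herglotz function, in the manner of Levin and Ostrovskii [LO60]. For Gaussian convolutions there is a classical contour adapted to the initial data [Bia97, Joh01]. We instead use level lines of an elementary function, along which *every* Herglotz factor contributes monotonically. This gives estimates that are uniform in the top row, and the classification then follows by compactness.

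### 1.2 The determinantal structure

For a site $p=(u,r)$ with $1\le r<n$, put $m=n-r$ and call $[u-m,u]$ its *window*. Define
$$W_p(w)=\prod_{j=u-m}^{u}(w-j),\qquad \Phi_p(w)=\frac{\prod_{i=1}^n(w-x_i)}{W_p(w)},\qquad D_p(w)=(w-u)(w-u+m).$$
The zeros of $\Phi_p$ are the top-row particles outside the window, and its poles are the top-row holes inside it.

By [Pet14, Theorem 5.1] (see also [DM15]), the particles form a determinantal process with kernel
$$K(p,q)=-\phi(p,q)+\frac{m_q!}{(m_p-1)!}\frac1{(2\pi i)^2}\oint dw\oint dz\,\frac{\Phi_q(w)}{\Phi_p(z)D_p(z)(w-z)},\tag{1.2}$$
where
$$\phi(p,q)=1_{(r_q>r_p,\ u_q\ge u_p)}\binom{u_q-u_p+r_q-r_p-1}{r_q-r_p-1}.$$
The $z$-contour surrounds all $x_i\ge u_p$ and no $x_i\le u_p-m_p$. The $w$-contour surrounds the $z$-contour and the window of $q$. The holes are determinantal with kernel $1_{(p=q)}-K(p,q)$.

### 1.3 The asymptotic shape

The following assumption is used in Theorems 1.3 and 1.4, but not in Theorem 1.2.

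**Assumption 1.1.** The points $x_i/n$ stay in a fixed compact interval, and their empirical measure converges weakly to a measure $\mu$.

For $\chi\in\mathbb R$ and $0<\eta<1$, put $\mathsf D(w)=(w-\chi)(w-\chi-\eta+1)$ and
$$f'(w)=\int\frac{\mu(dx)}{w-x}-\int_{\chi+\eta-1}^{\chi}\frac{dx}{w-x}.$$
Let $\mathfrak g$ be the measure equal to $|\mathsf D|\,\mu$ outside $[\chi+\eta-1,\chi]$ and to $|\mathsf D|\,(\mathrm{Leb}-\mu)$ inside. Then $\mathsf Df'=\eta w+\text{const}+\int\mathfrak g(dx)/(w-x)$. By Lemma 2.2 there is a unique $t=t(\chi,\eta)$ with $\operatorname{Im}t\ge0$ such that
$$\mathsf D(w)f'(w)=(w-t)(w-\bar t)\int\frac{\nu(dx)}{w-x}\tag{1.3}$$
for a positive measure $\nu$ of mass $\eta$.

The liquid region $\mathcal L$ is the set where $t\notin\mathbb R$. We call $(\chi,\eta)$ *oblique* if $t\in\mathbb R\setminus\{\chi,\chi+\eta-1\}$. This excludes the lattice directions. We call an oblique point *singular* if $t\in\operatorname{supp}\mathfrak g$.

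At a non-singular oblique point, $f'$ is analytic at $t$. If this zero is multiple, the point lies on the edge of [DM15]. If it is simple, it persists nearby, and the point is not on $\partial\mathcal L$. So every oblique point of $\partial\mathcal L$ that is not on the edge is singular. For the density $\frac{15}{16}(1-x^2)^2$ on $[-1,1]$, the example in the conjecture of [DM18], there are two segments of singular points, with $t=\pm1$.

### 1.4 Statement of main results

**The kernels.** Let $\mathcal C$ be the class of non-zero real multiples of the functions (1.1). Call $\Phi$ *Gaussian* if it is a multiple of $e^{\alpha_2\zeta^2+\alpha_1\zeta}$. For $\Phi\in\mathcal C$ and $\gamma$ in the upper half-plane $\mathbb H$, put
$$h(\gamma)=-\frac{\operatorname{Im}(\Phi'/\Phi)(\gamma)}{\operatorname{Im}\gamma},\qquad \tau_*(\Phi)=\inf_{\mathbb H}h\in[-\infty,\infty).$$
The process attached to $\Phi$ lives at times $\tau>\tau_*$.

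Given $\tau,\tau'>\tau_*$, choose $\gamma$ with $h(\gamma)<\min(\tau,\tau')$. Let $V$ be the vertical line through $\gamma$, oriented upwards. Let $\Gamma$ be the hyperbola
$$(\operatorname{Im}z)^2=(\operatorname{Im}\gamma)^2+\tfrac13(\operatorname{Re}z-\operatorname{Re}\gamma)^2,$$
oriented counter-clockwise around the region between its branches. Define
$$
\begin{aligned}
K_\Phi(\tau,X;\tau',X')={}&\frac1{(2\pi i)^2}\int_V dw\int_\Gamma dz\,\frac{\Phi(w)e^{\tau'w^2/2-X'w}}{\Phi(z)e^{\tau z^2/2-Xz}}\,\frac1{w-z}\\
&+\frac1{2\pi i}\int_{\bar\gamma}^{\gamma}e^{(\tau'-\tau)\zeta^2/2-(X'-X)\zeta}\,d\zeta-1_{(\tau'>\tau)}\frac{e^{-(X'-X)^2/(2(\tau'-\tau))}}{\sqrt{2\pi(\tau'-\tau)}}.
\end{aligned}\tag{1.4}
$$
The integrals converge by Lemma 2.3, and the value does not depend on $\gamma$ (Section 4.1). The extended sine kernel $K_{\sin}$ is the second line of (1.4) with $\gamma=i/2$. For it we set $\tau_*=-\infty$.

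**The scaling.** A *frame* is a sequence of triples $(p_0,\sigma,\rho)$, where $p_0=(u_0,r_0)$ is a site, $\sigma\in\mathbb R$ and $\rho>0$, such that
$$\theta:=\frac{\sigma-u_0}{m_0}\ \text{ has a limit in }\mathbb R\setminus\{0,-1\},\qquad \ell:=\frac{m_0}\rho\to\infty,\qquad \frac{\ell^2}{m_0}\to\beta<\infty.$$
Let $\epsilon$ be the sign of $\theta(\theta+1)$. A site $(u,r)$ has the coordinates
$$\tau=\frac{\rho^2}{|\theta(\theta+1)|}\Big(\frac1m-\frac1{m_0}\Big),\qquad X=\frac{\rho\,(u-\sigma+\theta m)}{|\theta(\theta+1)|\,m}.\tag{1.5}$$
Thus $X$ measures displacement, on the scale $\ell$, from the line joining $p_0$ to $(\sigma,n)$. The time $\tau$ counts rows on the scale $\ell^2$. By *points* we mean particles if $\epsilon=1$ and holes if $\epsilon=-1$.

We say that the pattern *converges to* a kernel in the frame if the following holds for an open time interval $J$. On any finitely many rows whose times tend to distinct elements of $J$, the correlation functions of the points converge, locally uniformly in $X$, to the determinants of that kernel, and the point processes converge jointly in law. Here $J=(\tau_*,\infty)$ if $\beta=0$, and $J$ is some neighbourhood of $0$ if $\beta>0$.

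For $r\ge2$, the function $D_p\Phi_p'/\Phi_p$ has exactly one zero $c=c(p)$ that either lies in $\mathbb H$, or is real with non-negative derivative (Lemma 2.1). Define the *natural scale* and the *natural length* of $p$ by
$$\rho(p)=\inf\Big\{y>0:\ y\ge2\operatorname{Im}c,\ \ y\,\Big|\frac{\Phi_p'}{\Phi_p}(\operatorname{Re}c+iy)\Big|\ge1\Big\},\qquad \ell(p)=\frac m{\rho(p)}.$$

**Theorem 1.2.** *Take arbitrary top rows, and sites $p_0$ such that $(c(p_0)-u_0)/m_0$ has a limit in $\mathbb R\setminus\{0,-1\}$ and $\ell(p_0)\to\infty$. Then, along a subsequence, $(p_0,\operatorname{Re}c(p_0),\rho(p_0))$ is a frame in which the pattern converges either to $K_{\sin}$, or to $K_\Phi$ for some $\Phi\in\mathcal C$ with $\tau_*(\Phi)<0$.*

Under Assumption 1.1, the hypotheses hold whenever $p_0/n$ tends to an oblique point (Lemma 2.2). Proposition 3.1 identifies $\Phi$ as the limit of the rescaled function $\Phi_{p_0}^{\,\epsilon}$. The next theorem shows that nothing is gained by scaling differently.

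**Theorem 1.3.** *Under Assumption 1.1, let $(u_n,r_n)/n$ tend to an oblique point, and let $0<L_n=o(n)$. Suppose that the points of row $r_n$, in the coordinate $(u-u_n)/L_n$, converge in law to a locally finite point process $\Xi$. Then one of the following holds.*

1. *$\Xi$ is almost surely supported on a fixed locally finite set.*
2. *$\Xi$ is an affine image of the time-zero section of the process with kernel $K_{\sin}$, or with kernel $K_\Phi$ for some $\Phi\in\mathcal C$ with $\tau_*<0$.*

Call the top rows *isolated* if their rescaled particles and holes converge in Hausdorff distance to $\operatorname{supp}\mu$ and $\operatorname{supp}(\mathrm{Leb}-\mu)$ respectively. This is the condition under which [DM18] obtain the Airy kernel at typical edge points. At singular points it restricts nothing.

**Theorem 1.4.**

1. *Under Assumption 1.1, let $(\chi,\eta)$ be singular, and let $\mathcal K$ be $K_{\sin}$ or $K_\Phi$ for any $\Phi\in\mathcal C$. Then there are top rows with the same limit $\mu$, and a frame with $\beta=0$ and $p_0/n\to(\chi,\eta)$, in which the pattern converges to $\mathcal K$. If the given top rows are isolated, so are the new ones.*
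2. *Gaussian functions give the empty process. Every other $\Phi\in\mathcal C$ gives a process that is non-empty with positive probability at each time $\tau>\tau_*$, and differs from the sine process. Its law determines $\Phi$ up to a constant factor.*

Non-universality is also visible for the most regular top rows. In Example 4.1, a density vanishing like a power $\alpha\in(1,2)$ gives fluctuations of order $n^{1/(1+\alpha)}$, with a different limit for each $\alpha$.

### 1.5 Other asymptotic situations

We do not treat the lattice directions $t\in\{\chi,\chi+\eta-1\}$, or points with $\eta\in\{0,1\}$. Limits of a different kind appear there, such as the GUE corners process and the cusp-Airy process [DJM16]. Our convergence is on finitely many rows, and we do not discuss uniform convergence of paths.

### 1.6 Notation

Dependence on $n$ is usually suppressed, and statements hold for all large $n$. In a frame we write $D=D_{p_0}$ and $w=\sigma+\rho\zeta$. Note that $D(\sigma)=\theta(\theta+1)m_0^2$.

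## 2. The roots of the steepest descent functions

### 2.1 The distinguished root

Put $\Psi_p=D_p\Phi_p'/\Phi_p$. Since $D_p$ is positive outside the window and negative inside,
$$\Psi_p(w)=(r-1)w+\text{const}+\sum_a\frac{g_a}{w-a},\qquad g_a=|D_p(a)|>0.\tag{2.1}$$
The sum is over the zeros and poles of $\Phi_p$, other than the ends of the window.

**Lemma 2.1.** *If $r\ge2$, then $\Psi_p$ has exactly one zero $c$ such that either $c\in\mathbb H$, or $c\in\mathbb R$ and $\Psi_p'(c)\ge0$. Moreover,*
$$\Psi_p(w)=(w-c)(w-\bar c)G(w),\qquad G(w)=\sum_a\frac{g_a}{|a-c|^2(w-a)}+\frac{\kappa}{w-c},\tag{2.2}$$
*where $\kappa=\Psi_p'(c)$ if $c$ is real, and $\kappa=0$ otherwise.*

*Proof.* If $\Psi_p$ has no poles, the claim is clear. If it has $k\ge1$ poles, it has $k+1$ zeros. Counting multiplicities, it has an odd number of zeros between consecutive poles, and an even number in each unbounded interval. So either there is a non-real zero, or some interval contains at least two zeros. In the second case, one of them has $\Psi_p'\ge0$.

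Partial fractions give (2.2). Since $\operatorname{Im}G<0$ on $\mathbb H$ and $G'<0$ on $\mathbb R$, every zero other than $c,\bar c$ is real and has $\Psi_p'<0$. ∎

We call $p$ a *liquid site* if $c(p)\in\mathbb H$.

**Lemma 2.2.** *Under Assumption 1.1, the point $t$ in (1.3) exists and is unique. If $p/n\to(\chi,\eta)$, then $c(p)/n\to t$. If $(\chi,\eta)$ is oblique, then also $\ell(p)\to\infty$.*

*Proof.* We have $n^{-2}\Psi_p(nw)\to\mathsf Df'(w)$ on $\mathbb H$. Also $n^{-2}\Psi_p(nw)=(r-1)w/n+O(1)$ for large $w$, so $c/n$ is bounded. The function $G$ is the Cauchy transform of a positive measure of mass $r-1$. Hence any subsequential limit of (2.2) gives a representation (1.3).

Suppose there are two representations, with points $t,t'$ and Cauchy transforms $G_1,G_2$. If one of the points lies in $\mathbb H$, then $t=t'$, since Cauchy transforms do not vanish there. If both are real and $t\neq t'$, then as $y\downarrow0$,
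$$\frac{G_2(t+iy)}{iy}=\frac{iy\,G_1(t+iy)}{(t+iy-t')^2}\to\frac{\nu(\{t\})}{(t-t')^2}\ge0.$$
But the real part of the left side is negative, and decreases as $y\downarrow0$. This proves uniqueness, and hence convergence.

Finally, let $t$ be real. For each fixed $y>0$ we have $f'(t+iy)\ne0$, so $\rho(p)\le yn$ for large $n$. ∎

### 2.2 The limiting functions

**Lemma 2.3.** *Let $\Phi\in\mathcal C$ and $\gamma\in\mathbb H$, and write $(\Phi'/\Phi)(\gamma)=X_0-\tau_0\gamma$ with $X_0\in\mathbb R$ and $\tau_0=h(\gamma)$. Then $|\Phi(\zeta)e^{\tau_0\zeta^2/2-X_0\zeta}|$ is maximal at $\gamma$ along $V$, and minimal at $\gamma$ along $\Gamma$. If $\Phi$ is not Gaussian, then $\sup h=\infty$.*

*Proof.* By (1.1), the logarithmic derivative of $\Phi(\zeta)e^{\tau_0\zeta^2/2-X_0\zeta}$ is $(\zeta-\gamma)(\zeta-\bar\gamma)H(\zeta)$, where
$$H(\zeta)=-4\alpha_4\zeta+\text{real const}+\sum_a\frac1{|a-\gamma|^2}\Big(\frac1{\zeta-a}+\frac a{1+a^2}\Big)$$
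and the sum is over the zeros of $\Phi$. So $\operatorname{Im}H\le0$ on $\mathbb H$. Moving away from $\gamma$ in $\mathbb H$, the differential $(\zeta-\gamma)(\zeta-\bar\gamma)\,d\zeta$ is a negative multiple of $i$ along $V$, and a positive multiple of $i$ along $\Gamma$. This gives the first claim.

For the second, $h$ is unbounded above near any zero of $\Phi$. If there are no zeros, then $h(x+iy)=4\alpha_4(3x^2-y^2)-6\alpha_3x-2\alpha_2$, which is unbounded above unless $\alpha_3=\alpha_4=0$. ∎

In particular, the integrand of (1.4) has Gaussian decay in both variables.

### 2.3 Compactness at the natural scale

In a frame, put $F_n(\zeta)=\Phi_{p_0}(\sigma+\rho\zeta)^\epsilon$, normalised by a non-zero real constant. On any fixed disc it is eventually analytic, with only real zeros. We consider two conditions.

- **(A)** $F_n\to\Phi\in\mathcal C$ locally uniformly on $\mathbb C$, and either $\beta=0$ or $\tau_*(\Phi)<0$.
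- **(B)** For some $M_n\to\infty$, the functions $F_n'/(M_nF_n)$ converge locally uniformly on $\mathbb H$, and the only zero of the limit is a simple zero at $i/2$.

**Lemma 2.4.** *In the setting of Theorem 1.2, along a subsequence, $(p_0,\operatorname{Re}c,\rho(p_0))$ is a frame satisfying either (B), or (A) with $\tau_*<0$. If the sites $p_0$ are liquid, then $\Phi$ is not Gaussian.*

*Proof.* We first show that $\ell^2=O(m_0)$. One of the two sets, zeros or poles of $\Phi_{p_0}$, consists of distinct integers at distance at least a constant times $m_0$ from $c$. It is the set of poles if $\epsilon=1$, and the set of zeros if $\epsilon=-1$. The sum of $|c-a|^{-2}$ over this set is $O(1/m_0)$.

The sum over the other set is no larger. This follows from $\operatorname{Im}(\Phi_{p_0}'/\Phi_{p_0})(c)=0$ if $c\in\mathbb H$, and from $\Psi'_{p_0}(c)\ge0$ if $c$ is real. At $w=\sigma+i\rho$ we have $|w-a|\ge|c-a|$. Subtracting the value $0$ at $c$ therefore gives
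$$1\le\rho\,\Big|\frac{\Phi_{p_0}'}{\Phi_{p_0}}(w)\Big|\le\rho^2\sum_a\frac1{|c-a|^2}=O\Big(\frac{\rho^2}{m_0}\Big).$$
So we have a frame along a subsequence.

Put $\gamma_n=(c-\sigma)/\rho\in i[0,\frac12]$ and $G_n(\zeta)=\rho^3G(w)/|D(\sigma)|$. By (2.2),
$$\frac{F_n'}{F_n}(\zeta)=(\zeta-\gamma_n)(\zeta-\bar\gamma_n)\,G_n(\zeta)\,\frac{D(\sigma)}{D(w)},$$
and the last factor tends to $1$ locally uniformly. By the definition of $\rho$, $|G_n(i)|$ is bounded below. It is also bounded above unless $\gamma_n=i/2$.

The functions $G_n$ map $\mathbb H$ into the lower half-plane. If $M_n=|G_n(i)|\to\infty$, then a subsequence of $G_n/M_n$ converges to a function without zeros, and (B) holds.

Otherwise we may assume that $G_n\to G_\infty\not\equiv0$ and $\gamma_n\to\gamma_\infty$. The residues of $G_n$ in any $[-R,R]$ have a bounded sum, since $\operatorname{Im}G_n(i)$ is bounded. Each zero of $F_n$ in $[-R,R]$ carries a residue that is bounded below. So there are boundedly many such zeros, and we may assume that they converge.

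Away from the limiting positions of the poles of $G_n$, the functions $F_n'/F_n$ are locally bounded. By the maximum principle, they are locally bounded everywhere once their principal parts are removed. Hence $F_n/|F_n(i)|$ converges along a subsequence to a real entire function $\Phi$, with
$$\frac{\Phi'}{\Phi}=(\zeta-\gamma_\infty)(\zeta-\bar\gamma_\infty)\,G_\infty.$$
The Nevanlinna representation of $G_\infty$ shows that the non-zero zeros $a_j$ of $\Phi$ satisfy $\sum a_j^{-4}<\infty$. It also shows that $\Phi'/\Phi$ differs from the logarithmic derivative of the canonical product in (1.1) by a real polynomial of degree at most $3$, with non-positive cubic coefficient. Thus $\Phi\in\mathcal C$.

We have $h(i)=(1-|\gamma_\infty|^2)\operatorname{Im}G_\infty(i)$. This is negative unless $G_\infty$ is a non-zero real constant, and in that case $h$ is unbounded below. Hence $\tau_*<0$.

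Finally, suppose that $\Phi$ is Gaussian. Then $F_n'/F_n$ converges on $\mathbb C$ to a non-zero polynomial of degree at most one. By Hurwitz's theorem, it cannot have two distinct zeros $\gamma_n,\bar\gamma_n$ in the unit disc. ∎

## 3. Steepest descent analysis

Theorem 1.2 follows from Lemma 2.4 and the next proposition.

**Proposition 3.1.** *In any frame, (A) implies convergence to $K_\Phi$, and (B) implies convergence to $K_{\sin}$.*

The map $(u,r)\mapsto(m-u,r)$ preserves the model and reflects the top row. It sends $\theta$ to $-1-\theta$, $X$ to $-X$ and $\zeta$ to $-\zeta$, and (1.4) is covariant under this reflection. So we assume from now on that $\theta>-1$.

### 3.1 Contours of descent and ascent

Given $\gamma_n\to\gamma\in\mathbb H$, put $\omega=\sigma+\rho\gamma_n$. For $w\in\mathbb H$ define
$$S(w)=\int_\omega^w\frac{(v-\omega)(v-\bar\omega)}{D(v)}\,dv,\qquad T(w)=\operatorname{Re}\int_\sigma^w\frac{v-\sigma}{D(v)}\,dv,$$
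and put $\Lambda(w)=\log(1+|w-\sigma|^2/m_0^2)$. None of these functions involves the top row. The following lemma is proved in Section 5.

**Lemma 3.2.** *There are simple curves $\mathcal W$ and $\mathcal Z$, symmetric about $\mathbb R$ and meeting only at $\omega,\bar\omega$, on whose upper halves $\operatorname{Re}S=0$. They have the following properties, with $C_0$ depending only on $\lim\theta$.*

1. *$\mathcal W$ is closed and surrounds the window of $p_0$ counter-clockwise. $\mathcal Z$ comes down from infinity, crosses $\mathbb R$ once, inside the window, and returns to infinity. Moving away from $\omega$ in $\mathbb H$, $\operatorname{Im}S$ decreases along $\mathcal W$ and increases along $\mathcal Z$.*
2. *In the coordinate $\zeta$, the pair $(\mathcal W,\mathcal Z)$ converges, locally in $C^1$, to $(V,\Gamma)$ if $\epsilon=1$. If $\epsilon=-1$, it converges to $\Gamma$ and $V$, with $V$ reversed.*
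3. *Both curves stay at distance at least $m_0/C_0$ from the ends of the window, and $\mathcal W$ stays within $C_0m_0$ of $\sigma$. Their parts within distance $y$ of $\sigma$ have length $O(y)$. Outside a large fixed disc in the coordinate $\zeta$, each is at distance at least $\rho$ from the other.*
4. *We have $-T\ge\Lambda/C_0-O(\ell^{-2})$ on $\mathcal W$, and $T\ge\Lambda/C_0-O(\ell^{-2})$ on $\mathcal Z$. Along either curve,*
$$\int_\omega^w\frac{|v-\sigma|\,|dv|}{|D(v)|}\le C_0\Lambda(w)+O(\ell^{-2}),\qquad \int_\omega^w\frac{m_0\,|dv|}{|D(v)|}\le C_0\sqrt{\Lambda(w)}+O(\ell^{-1}).$$

Fix finitely many times in $J$. We choose $\gamma_n$ so that
$$(F_n'/F_n)(\gamma_n)\to X_0-\tau_0\gamma,\tag{3.1}$$
where $X_0$ is real and $\tau_0$ is smaller than all these times. Under (A), take $\gamma_n=\gamma$ with $h(\gamma)$ small enough. Under (B), Hurwitz's theorem gives $\gamma_n\to i/2$ for any prescribed $X_0$ and $\tau_0$. If $\beta>0$, we first fix $\tau_0<0$, and then take $J$ to be a sufficiently small neighbourhood of $0$.

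### 3.2 Estimates along the contours

Let $p$ be a site whose time tends to one of the fixed times, and whose coordinate $X$ is bounded. Put
$$\Delta=m_0-m,\qquad \xi=u-u_0-\theta\Delta.$$
By (1.5), $\xi=O(\ell)=O(\sqrt{m_0})$ and
$$\Delta=|\theta(\theta+1)|\,\ell^2\,\tau\,\frac m{m_0},\qquad \frac{m_0}m=1+|\theta(\theta+1)|\,\tau\,(\beta+o(1)).$$
So $|\Delta|/m_0$ tends to $0$ if $\beta=0$, and is as small as we wish if $\beta>0$.

The ratio $\Phi_p/\Phi_{p_0}=W_{p_0}/W_p$ has zeros and poles only near the ends of the window. Let $e_p$ be its logarithmic derivative. Comparing sums with integrals gives, on the contours and near $\sigma$,
$$e_p(w)=\log\frac{w-u}{w-u_0}-\log\frac{w-u+m}{w-u_0+m_0}+O\Big(\frac{m_0}{|D(w)|}\Big).$$
Put $D_s(w)=(w-u_0-\theta s)(w-u_0+m_0-(\theta+1)s)$. Differentiating the main term in $\Delta$ and $\xi$ gives
$$e_p(w)=(w-\sigma)\int_0^\Delta\frac{ds}{D_s(w)}-\frac{\xi m}{D_\Delta(w)}+O\Big(\frac{m_0}{|D(w)|}\Big).\tag{3.2}$$
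Here $D_s=D\cdot(1+O(|s|/m_0))$ and $D_s(\sigma)=\theta(\theta+1)(m_0-s)^2$. In particular, locally uniformly in $\zeta$,
$$\epsilon\rho\,e_p(\sigma+\rho\zeta)=\tau\zeta-X+o(1).\tag{3.3}$$

**Lemma 3.3.** *There are $C,\delta>0$ such that, for $w\in\mathcal W$ and $z\in\mathcal Z$,*
$$\Big|\frac{\Phi_p(w)}{\Phi_p(\omega)}\Big|\le Ce^{-\delta\ell^2\Lambda(w)},\qquad \Big|\frac{\Phi_p(\omega)}{\Phi_p(z)}\Big|\le Ce^{-\delta\ell^2\Lambda(z)}.$$
*The same bounds hold for the function $\Phi_q/\Phi_p$ in place of $\Phi_p$, if the limiting time of $q$ exceeds that of $p$.*

*Proof.* By (2.1), there are real $\lambda,\lambda'$ such that
$$\Psi_{p_0}(w)=(w-\omega)(w-\bar\omega)H(w)+\lambda(w-\sigma)+\lambda',\qquad H(w)=\sum_a\frac{g_a}{|a-\omega|^2(w-a)}.\tag{3.4}$$
Setting $w=\omega$ and using (3.1) gives
$$\lambda=|\theta(\theta+1)|\,\ell^2(-\tau_0+o(1)),\qquad \lambda'=O(m_0\ell).$$
We have $\operatorname{Im}H\le0$ on $\mathbb H$, and $dS$ is purely imaginary on the contours. By part 1 of Lemma 3.2, $\operatorname{Re}\int_\omega^wH\,dS$ is therefore non-positive on $\mathcal W$ and non-negative on $\mathcal Z$. This is the only place where the global form of the top row enters.

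By (3.2), (3.4) and part 4 of Lemma 3.2,
$$\log\Big|\frac{\Phi_p(w)}{\Phi_p(\omega)}\Big|=\operatorname{Re}\int_\omega^wH\,dS+(\lambda+\Delta)T(w)+O\Big(\frac{\Delta^2}{m_0}\Lambda(w)\Big)+O\big(\ell\sqrt{\Lambda(w)}+1\big).$$
The constant in the first error term depends only on $\lim\theta$. By our choice of $\tau_0$ and $J$, the number $\lambda+\Delta$ is positive, of order $\ell^2$, and larger than any prescribed multiple of $\Delta^2/m_0$. Part 4 of Lemma 3.2 now gives the bounds in $\mathbb H$. They extend to the rest of the contours by continuity and symmetry.

For $\Phi_q/\Phi_p$, subtract two copies of (3.2). The main term is then $(\Delta_q-\Delta_p)T$, and the same argument applies. ∎

Comparing coefficients of $w$ in (3.4) gives $r_0-1\ge\lambda$. Hence $r=r_0+\Delta>1$, so the rows we use do exist.

### 3.3 Proof of Proposition 3.1

Consider the rational function
$$R(z)=\frac{m_q!}{(m_p-1)!}\,\frac{W_p(z)}{W_q(z)D_p(z)}.$$
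Its poles near the right end of the window are the integers in $[u_p,u_q]$. Let $\Sigma$ be the sum of the residues at these poles.

If $r_q>r_p$ and $u_q\ge u_p$, then $R$ has no other poles. In this case $\Sigma$ is the $m_q$-th finite difference of a falling factorial, divided by $(m_p-1)!$, and this is the binomial coefficient in $\phi$. Thus $\phi=1_{(r_q>r_p)}\Sigma$ in all cases. If $r_q=r_p$, then $\Sigma=1_{(p=q)}$: for $u_q>u_p$ there are no other poles and $R=O(z^{-2})$, while for $p=q$ we have $R=m/D_p$.

In (1.2), take the $z$-contour to be $\mathcal Z$, closed by a large arc on the right. Shrink the $w$-contour to $\mathcal W$. This picks up the residue at $w=z$ for $z$ outside $\mathcal W$, which contributes $\frac1{2\pi i}\int_{\bar\omega}^\omega R\,dz$ along a path passing to the right of the windows. The large arc can then be removed, since the $z$-integrand is $O(z^{-2})$.

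Let $I$ be the double-integral term of (1.2) taken over $\mathcal W\times\mathcal Z$. Let $I'=\frac1{2\pi i}\int_{\bar\omega}^\omega R\,dz$ along the straight segment. If $\epsilon=-1$, straightening the path crosses the poles counted by $\Sigma$. Hence
$$
\begin{aligned}
K(p,q)&=I+I'-1_{(r_q>r_p)}\Sigma&&\text{if }\epsilon=1,\\
1_{(p=q)}-K(p,q)&=-I-I'-1_{(r_q<r_p)}\Sigma&&\text{if }\epsilon=-1.
\end{aligned}\tag{3.5}
$$
When the last term is present, $u_q-u_p=\theta(\Delta_q-\Delta_p)+O(\ell)$ is positive. The sum $\Sigma$ then equals $\frac1{2\pi i}\int R\,dz$, taken over $\mathcal W$ in the first line and over $\mathcal Z$ in the second.

Multiply (3.5) by
$$\frac{|\theta(\theta+1)|\,m_p}{\rho}\cdot\frac{g(p)}{g(q)},\qquad g(p)=m_p!\,\frac{W_{p_0}}{W_p}(\sigma).$$
The first factor is the number of sites per unit of $X$. The second does not change determinants. Now pass to the coordinate $\zeta$. By (3.3), the differential $R\,dz$ becomes
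$$\epsilon\exp\Big(\epsilon\Big[(\tau_q-\tau_p)\frac{\zeta^2}2-(X_q-X_p)\zeta\Big]\Big)\,d\zeta+o(1).$$

Lemma 3.3 bounds the integrands by products of factors $C(1+|\zeta|^2/\ell^2)^{-\delta\ell^2}$, times $1/|w-z|$ in the double integral. The contours cross transversally. With Lemma 3.2, this gives uniform integrability.

Under (A) we may therefore pass to the limit in every term. If $\epsilon=1$ we obtain $K_\Phi(p,q)$. If $\epsilon=-1$, the roles of $w$ and $z$ are exchanged and we obtain the transpose $K_\Phi(q,p)$.

Under (B), we must show that $I$ contributes nothing. Consider the variable whose contour tends to $V$, and fix the other variable. On a compact arc that avoids $\gamma$, $\bar\gamma$ and $\mathbb R$, the integrand is $F_n/|F_n(\gamma_n)|$ times a function that is bounded in $C^1$. The first factor is bounded by Lemma 3.3. Its logarithmic derivative has order $M_n$, and the derivative of that is $O(M_n)$. Integration by parts shows that the integral over the arc is $O(1/M_n)$. Uniform integrability handles the rest of the contours. The other terms converge as before, and give $K_{\sin}$.

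The convergence is locally uniform in $X_p$ and $X_q$, so the correlation functions converge. By Hadamard's inequality, the $k$-point functions are at most $C^kk^{k/2}$ on compact sets. This gives convergence in law. ∎

## 4. The classification

### 4.1 Proof of Theorem 1.4, part 1

By reflection we may assume that $t>\chi+\eta-1$. It suffices to arrange (A) or (B) with $\beta=0$.

**Step 1: moving along the singular segment.** By (1.3), $\int\mathfrak g(dx)/(x-t)^2\le\eta$. So $f'(t)$ and $f''(t)$ are given by absolutely convergent integrals, and
$$f'(t)=0,\qquad \kappa:=\epsilon f''(t)=\frac{\nu(\{t\})}{|\mathsf D(t)|}\ge0.$$
Move $(\chi,\eta)$ slightly along the line towards $(t,1)$. Then $f'(t)$ remains $0$, while $\kappa$ increases by the increment of $1/(|\theta(\theta+1)|(1-\eta))$. Hence the given point is a limit of singular points with the same $t$ and with $\kappa>0$.

**Step 2: polynomials times Gaussians.** Work at such a point with $\kappa>0$. Let $Q$ be a polynomial with real zeros $a_1,\dots,a_N$, and let $b>0$ and $d\in\mathbb R$. Put $\sigma=nt$ and $\rho=\sqrt{bn/\kappa}$.

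Remove from the top row all points within distance $\delta_nn$ of $\sigma$, where $\delta_n\to0$ slowly. (For $\epsilon=-1$ this means filling the holes.) Then insert $N$ points at distinct integers $\sigma+\rho a_j+O(1)$. Restore the number of particles by adding or removing $o(n)$ particles at the left end of the row.

These changes preserve Assumption 1.1. They also preserve isolation. Indeed, they occur within $o(n)$ of $nt$ and of $n\min\operatorname{supp}\mu$. Both $t$ and $\min\operatorname{supp}\mu$ lie in both supports, the former because $\int\mathfrak g(dx)/(x-t)^2<\infty$. Neither support has isolated points.

Write $F_n$ as the product of the factors of the inserted points and a remainder. The first part tends to $Q$. If $\delta_n\to0$ slowly enough, the logarithm of the remainder is
$$\text{const}+o(\sqrt n)\,\zeta+\tfrac12(b+o(1))\zeta^2+O\Big(\frac{\rho}{\delta_nn}\Big),$$
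where the linear coefficient does not depend on $\zeta$ and the last term tends to $0$. Increasing $u_0$ by one changes the linear coefficient by an amount of order $n^{-1/2}$, with a fixed sign. So a shift of $u_0$ by $o(n)$ makes this coefficient tend to $d$. Then $F_n\to Q(\zeta)e^{b\zeta^2/2+d\zeta}$.

**Step 3: density.** Every $\Phi\in\mathcal C$ is a locally uniform limit of such functions with $b\to\infty$. To see this, first truncate the product in (1.1). This leaves a polynomial times $e^{-\alpha_4\zeta^4+\alpha_3\zeta^3+\cdots}$, with a new value of $\alpha_3$. Next, as $a\to\infty$, consider
$$(1-\zeta/a)^{N}(1+\zeta/a)^{N'},\qquad N+N'=4\alpha_4a^4+a^{7/2}+O(1),\quad N'-N=3\alpha_3a^3+O(1).$$
Its logarithm is
$$(N'-N)\frac\zeta a-(N+N')\frac{\zeta^2}{2a^2}+\alpha_3\zeta^3-\alpha_4\zeta^4+o(1).$$
The first two terms are corrected by a Gaussian factor whose coefficient $b$ tends to infinity.

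A diagonal argument, combining Steps 1–3, now gives $F_n\to\Phi$ with $p_0/n\to(\chi,\eta)$, $\rho=o(n)$ and $\rho^2/n=b/\kappa\to\infty$. This is (A) with $\beta=0$. A further diagonal argument with $\Phi=e^{M(\zeta^3/3+\zeta/4)}$ and $M\to\infty$ gives (B). ∎

In particular, each $K_\Phi$ is the limit of a sequence of kernels that does not involve $\gamma$. So (1.4) is independent of $\gamma$, and defines a point process.

### 4.2 Proof of Theorem 1.4, part 2

Fix $\tau>\tau_*$ and put $F(\zeta)=\Phi(\zeta)e^{\tau\zeta^2/2}$. Let $\widetilde K$ be (1.4) without its last term. It is entire in $X$ and $X'$. At equal times,
$$(\partial_X+\partial_{X'})\widetilde K=-A(X')B(X),\tag{4.1}$$
where
$$A(X)=\frac1{2\pi i}\int_VF(w)e^{-Xw}\,dw,\qquad B(X)=\frac1{2\pi i}\int_\Gamma\frac{e^{Xz}}{F(z)}\,dz.$$
By Fourier inversion, $A\not\equiv0$.

We claim that $B\equiv0$ forces $\Phi$ to be Gaussian. By Lemma 2.3, $|1/F(z)|\le Ce^{-\delta|z|^2}$ on $\Gamma$. If $B\equiv0$, then for all $s\in\mathbb C$ and $w\notin\Gamma$,
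$$\mathcal I(w):=\int_\Gamma\frac{dz}{F(z)(z-w)}=\int_\Gamma\frac{e^{s(z-w)}\,dz}{F(z)(z-w)}.$$
Taking $s=\delta\bar w$ gives $|\mathcal I(w)|\le Ce^{-\delta|w|^2/2}$ at distance at least $1$ from $\Gamma$. The regions above and below $\Gamma$ contain sectors of opening greater than $\pi/2$. So $\mathcal I$ vanishes there, by the Phragmén–Lindelöf principle.

By the jump relation, $\mathcal I=2\pi i/F$ between the branches. Hence $F$ has no zeros, and tends to infinity at least as fast as $e^{\delta x^2/2}$ at both ends of $\mathbb R$. This forces $\alpha_4=\alpha_3=0$, which proves the claim.

So for non-Gaussian $\Phi$, (4.1) shows that the density $\widetilde K(X,X)$ is not constant. The process is therefore non-empty with positive probability, and it is not the sine process.

For Gaussian $\Phi$, cut $\Gamma$ into two curves, one on each side of $V$. The residue at $w=z$ shows that $\widetilde K$ equals the double integral over these curves, which vanishes by Cauchy's theorem. The last term of (1.4) is strictly triangular in time, so all determinants vanish and the process is empty.

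It remains to recover a non-Gaussian $\Phi$ from its process. Consider two points $1=(\tau,X_1)$ and $2=(\tau',X_2)$ with $\tau<\tau'$, and let $\mathsf p$ be the heat kernel in (1.4). The truncated two-point function is
$$\big(\mathsf p(1,2)-\widetilde K(1,2)\big)\,\widetilde K(2,1).$$
It is entire in $X_1,X_2$. Take $X_2-X_1$ imaginary and non-zero, and let $\tau'\downarrow\tau$. Then $\mathsf p\to\infty$, and dividing by $\mathsf p$ recovers $\widetilde K$ at equal times.

By (4.1), this determines $A$ up to a constant factor. By Lemma 2.3 and Fourier inversion, $\int A(X)e^{wX}dX$ converges and equals $F(w)$ in a vertical strip around $\gamma$. The set where a Laplace transform converges absolutely is a strip, so $A$ determines $F$. ∎

### 4.3 Proof of Theorem 1.3

We pass to subsequences freely. By Lemma 2.2, Theorem 1.2 applies to any sequence of sites of row $r_n$ within $O(L_n)$ of $u_n$. We consider only such sites.

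If some sequence has $\ell(p)/L_n\to a\in(0,\infty)$, then Theorem 1.2 gives alternative 2. If some sequence has $\ell(p)/L_n\to\infty$, then the density of points is $O(1/\ell(p))$ within distance $\ell(p)$ of $p$, and $\Xi$ is empty. So we may assume that $\ell(p)=o(L_n)$, uniformly on bounded sets of the rescaled coordinate.

**Step 1: liquid sites accumulate on a locally finite set.** By Lemma 2.4 and part 2 of Theorem 1.4, every limit at liquid sites is non-empty with positive probability. By a subsequence argument there are therefore $C,\delta>0$ with the following property on a given bounded set. For every liquid site $p$, there is a point within $C\ell(p)$ of $p$ with probability at least $\delta$.

We may assume that the rescaled sets of liquid sites converge locally to a closed set $\mathcal A$. If $\mathcal A$ has $k$ elements in a bounded open interval, then with probability at least $\delta/2$ the interval contains at least $\delta k/2$ points. Tightness bounds $k$. So $\mathcal A$ is locally finite.

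**Step 2: away from $\mathcal A$ all limits are Gaussian.** Fix a compact interval disjoint from $\mathcal A$, and any sequence of sites $p$ in it. These sites are not liquid, so (B) does not occur, and we obtain a limit $\Phi$ with $\tau_*<0$.

Suppose that $\Phi$ is not Gaussian. By Lemma 2.3 there is $\gamma\in\mathbb H$ with $h(\gamma)=0$, so that $X_0=(\Phi'/\Phi)(\gamma)$ is real. By (3.3) and Hurwitz's theorem, the sites of the row with $X\to X_0$ are liquid. They lie within $o(L_n)$ of $p$, which is a contradiction.

Thus $\Phi$ is a multiple of $e^{b\zeta^2/2}$ with $b>0$. Apply (3.3) and Hurwitz's theorem to the next site $p'$ of the row. This shows that $c(p')-c(p)=o(\rho(p))$. Also, $\Phi_p^\epsilon$ has no zero within $2\rho(p)$ of $c(p)$. Both statements hold uniformly on the interval, because the sequence was arbitrary.

**Step 3: there are no points away from $\mathcal A$.** In the natural frame of $p$, take the contours of Lemma 3.2 with $\gamma=i$. One of them tends to $\Gamma$. Delete its part with $|\operatorname{Re}\zeta|<1$, and reconnect the ends by two vertical segments. This splits it into a left and a right curve, both disjoint from the other contour. No pole is crossed.

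When we deform (1.2) to these contours with $q=p$, the residue at $w=z$ contributes $\frac1{2\pi i}\oint m\,dz/D_p(z)$. For $\epsilon=1$ this integral is over the right curve, and equals $0$. For $\epsilon=-1$ it is over all of $\mathcal Z$, and equals $1$.

On the same contours, define
$$\mathcal N(p)=\frac1{(2\pi i)^2}\int dw\int dz\,\frac{\Phi_p(w)(w-u)}{\Phi_p(z)(z-u)}\,\frac1{(w-z)^2}.$$
By Step 2, the contours for $p$ and for $p'$ separate the poles in the same way. The identity
$$(z-u+m)(w-u)-(z-u)(w-u+m)=m(w-z)$$
then gives
$$K(p,p)-1_{(\epsilon=-1)}=\mathcal N(p)-\mathcal N(p').$$
Summing, the expected number of points in the interval is $\epsilon$ times the difference of the values of $\mathcal N$ at its two ends.

By Lemma 3.3 and dominated convergence, $\mathcal N(p)$ tends to a double integral of $e^{b(\zeta^2-\zeta'^2)/2}/(\zeta-\zeta')^2$. Here $\zeta'$ runs over two curves that bound regions on either side of $V$. In those regions the integrand is analytic and decays, so the limit is $0$.

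Hence $\Xi$ has no points outside $\mathcal A$, and alternative 1 holds. ∎

### 4.4 An example with quantile top rows

**Example 4.1.** Suppose that $\mu$ has density $(t-x)^\alpha$ near the right end $t$ of its support, where $1<\alpha<2$. Let the top row consist of the quantiles of $\mu$, so that near $nt$,
$$x_j=\lfloor nt-\rho a_j\rfloor,\qquad a_j=j^{1/(1+\alpha)},\qquad \rho=n\Big(\frac{1+\alpha}n\Big)^{1/(1+\alpha)}.$$

Consider the line through $(t,1)$ on which $f'(t)=0$. On it,
$$\mathsf D(t)f''(t)=\eta-\int\frac{\mathfrak g(dx)}{(x-t)^2}.$$
So $f''(t)$ is positive for $\eta$ near $1$ and negative for $\eta$ near $0$, and it vanishes at a singular point $(\chi,\eta)$.

Take $\sigma=nt$. The first two derivatives of $\log F_n$ at $0$ are $o(\rho)$ and $o(\rho^2/n)$ at sites tending to this point. By (3.2), a shift of $p_0$ by $o(n)$ makes both tend to $0$.

Since $\rho^3/n^2\to0$ and $\sum a_j^{-3}<\infty$, we have $(\log F_n)'''\to2\sum_j(\zeta+a_j)^{-3}$. Also $\rho^2/n\to\infty$. So (A) holds with $\beta=0$ and
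$$\Phi(\zeta)=\prod_{j\ge1}\Big(1+\frac\zeta{a_j}\Big)\exp\Big(-\frac\zeta{a_j}+\frac{\zeta^2}{2a_j^2}\Big).$$
The fluctuations have order $\ell\asymp n^{1/(1+\alpha)}$, strictly between $n^{1/3}$ and $n^{1/2}$. By Theorem 1.4, different values of $\alpha$ give different processes.

## 5. Existence of the contours

We prove Lemma 3.2. Partial fractions give
$$\operatorname{Re}S=\operatorname{Re}w+\frac{|u_0-\omega|^2}{m_0}\log|w-u_0|-\frac{|u_0-m_0-\omega|^2}{m_0}\log|w-u_0+m_0|+\text{const}.$$
This function is symmetric about $\mathbb R$, and harmonic away from the ends of the window. Its only critical points are simple saddles at $\omega$ and $\bar\omega$.

**Topology.** The ends of the window divide $\mathbb R$ into three intervals. On each of them, $\operatorname{Re}S$ is strictly monotone with range $\mathbb R$. So it has exactly three real zeros,
$$x_L<u_0-m_0<x_M<u_0<x_R.$$
Since $S'\to1$ at infinity, exactly one arc of the zero set tends to infinity in $\mathbb H$, and it is asymptotically vertical.

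Four arcs of the zero set leave $\omega$. Along each of them $\operatorname{Im}S$ is strictly monotone, so none returns to $\omega$. They therefore end at $\infty,x_L,x_M,x_R$, in this cyclic order.

Let $\mathcal W$ consist of the arcs to $x_L$ and $x_R$, with their reflections. Let $\mathcal Z$ consist of the other two arcs, with their reflections. Along the arc to infinity, $\operatorname{Im}S$ increases. The direction of monotonicity alternates around a saddle, so part 1 follows.

For the other parts we consider three ranges of $|w-\sigma|$. Let $\delta>0$ be small, depending only on $\lim\theta$, and let $R$ be large.

**The range $|w-\sigma|\le R\rho$.** Here $D(\sigma)S/\rho^3$ converges, with its derivatives, to $\int_\gamma^\zeta(v-\gamma)(v-\bar\gamma)\,dv$. The real part of this integral vanishes exactly on $V\cup\Gamma$. The signs of $\operatorname{Im}dS$ show which limit belongs to which contour, and part 2 follows. In this range $T$ and $\Lambda$ are $O(\ell^{-2})$.

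**The range $R\rho\le|w-\sigma|\le\delta m_0$.** Here
$$S=\frac{(w-\sigma)^3}{3D(\sigma)}\big(1+O(\delta+R^{-1})\big),\qquad S'=\frac{(w-\sigma)^2}{D(\sigma)}\big(1+O(\delta+R^{-1})\big).$$
So the zero set in $\mathbb H$ consists of three nearly radial arcs, at angles close to $\pi/6$, $\pi/2$ and $5\pi/6$. Moreover,
$$T=\frac{\operatorname{Re}\,(w-\sigma)^2}{2D(\sigma)}+O\Big(\frac{\delta\,|w-\sigma|^2}{m_0^2}\Big).$$
On each of the three arcs, $|T|$ is therefore comparable to $\Lambda$, and $T$ has the sign of $\operatorname{Im}dS$ in the outward direction.

**The range $|w-\sigma|\ge\delta m_0$.** Put $v=(w-u_0)/m_0$, and write $\theta$ for its limit. Then $S/m_0$ converges to
$$S_\infty(v)=\int_\theta^v\frac{(s-\theta)^2}{s(s+1)}\,ds,$$
which has no critical points in this range. Its real part is infinite at $0$ and $-1$. So the three arcs converge in $C^1$ on compact sets to disjoint level arcs of $\operatorname{Re}S_\infty$ that avoid these two points. Two of them are bounded. Along these limiting arcs, in the limit,
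$$dT=\operatorname{Re}\frac{dS_\infty}{v-\theta}=\frac{\operatorname{Im}v}{|v-\theta|^2}\,\operatorname{Im}dS_\infty .$$
Hence $T$ keeps the sign that it had in the middle range, and is bounded away from $0$.

On the unbounded arc, for large $|v|$, we have $S'=1+O(1/|v|)$ and $T=\log|v|+O(1)$, uniformly in $n$.

These descriptions give part 3 and the bounds on $T$ in part 4. The integral bounds in part 4 follow from the lengths of the arcs, and from the fact that $|D(w)|\asymp m_0^2+|w-\sigma|^2$ on the contours. ∎
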